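\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\dist}{\operatorname{dist}}

\title[The bounded Borel conjecture for $3$-manifolds]{The bounded Borel conjecture for $3$-manifolds\\ of finite asymptotic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ and $N$ be uniformly contractible Riemannian $3$-manifolds of bounded geometry and finite asymptotic dimension. We prove that every quasi-isometry from $M$ to $N$ lies at bounded distance from a bi-Lipschitz homeomorphism. This is the three-dimensional counterpart of the bounded rigidity theorem of Chang, Ferry and Yu. It applies to the universal covers of all closed aspherical $3$-manifolds, and to all Hadamard $3$-manifolds with curvature bounded below.
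\end{abstract}

\maketitle

Let $M$ be a complete Riemannian manifold. It is \emph{uniformly contractible} if for every $r$ there is an $R$ such that each $r$-ball contracts in the concentric $R$-ball. It has \emph{bounded geometry} if its sectional curvature is bounded and its injectivity radius is positive. It has \emph{finite asymptotic dimension} if there is an $n$ such that, for every $r$, it is covered by $n+1$ families of uniformly bounded sets, the members of each family being at least $r$ apart.

The bounded Borel conjecture predicts that a quasi-isometry between uniformly contractible manifolds of bounded geometry lies at bounded distance from a homeomorphism. Dranishnikov, Ferry and Weinberger \cite{DFW} showed that bounded geometry cannot be omitted. In dimensions at least five, Chang, Ferry and Yu \cite{CFY} proved the conjecture when the asymptotic dimension is finite or grows slowly enough, and Guentner, Tessera and Yu \cite{GTY} proved it under finite decomposition complexity. Both proofs use surgery theory. Here we treat dimension three.

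\begin{maintheorem}
Let $M$ and $N$ be uniformly contractible $3$-manifolds of bounded geometry, and suppose that $N$ has finite asymptotic dimension. Then every quasi-isometry $M\to N$ lies at bounded distance from a bi-Lipschitz homeomorphism.
\end{maintheorem}

The earlier three-dimensional results that we know depend on special geometry or give no bound on distances. For $N=\R^3$, one obtains a homeomorphism by rescaling and applying Jakobsche's approximation theorem \cite{Ja} and the Poincar\'e conjecture. For $M=N=\mathbb{H}^3$, the theorem follows from the extension theorem of Tukia and V\"ais\"al\"a \cite{TV}. Behrstock and Neumann \cite{BN} constructed bi-Lipschitz homeomorphisms between universal covers of graph manifolds. Brown and Tucker \cite{BT} extended Waldhausen's rigidity theorem \cite{Wa} to proper homotopy equivalences of end-irreducible $3$-manifolds, without metric control.

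Two classes of examples satisfy the hypotheses automatically. The first consists of the universal covers of closed aspherical $3$-manifolds, whose asymptotic dimension is finite by \cite[Theorem 5.1]{MS}; see also \cite[Theorem 4.32]{EM}.

\begin{maincorollary}
Every quasi-isometry between the fundamental groups of two closed aspherical Riemannian $3$-manifolds is induced by a bi-Lipschitz homeomorphism of their universal covers.
\end{maincorollary}

\noindent The second consists of the Hadamard $3$-manifolds with curvature bounded below. Their balls are contractible, and J{\o}rgensen and Lang \cite{JL} showed that their asymptotic dimension is at most three.

\begin{maincorollary}
Every quasi-isometry between Hadamard $3$-manifolds with curvature bounded below lies at bounded distance from a bi-Lipschitz homeomorphism.
\end{maincorollary}

We do not settle the conjecture when the asymptotic dimension is infinite. Finiteness is used only in Proposition~\ref{obstacle}. Note also that we assume bounded geometry in the Riemannian sense for both manifolds. This is more than the coarse condition of \cite{CFY,GTY}, and it is what makes a bi-Lipschitz conclusion possible.

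Section~\ref{sketch} outlines the argument and Section~\ref{partial} sets up its language. Sections~\ref{towers} and~\ref{obstacles} construct a subset of $N$, and Sections~\ref{formal} and~\ref{first} make the quasi-isometry a homeomorphism over it. Section~\ref{cutting} shows how to enlarge that subset, and Section~\ref{mainproof} finishes the proof.

\section{Sketch of the proof}\label{sketch}

The general plan is the one Gabai used for homotopy hyperbolic $3$-manifolds \cite{Ga1,Ga2}: first match neighborhoods of sets of codimension two, then apply Waldhausen's methods to their complements. Our difficulty is that every step loses some metric control. So there can be only finitely many steps, each carried out all over the manifold at once.

The first step makes the map a homeomorphism over a set $K_0\subset N$ whose pieces are bounded and far apart. Around each piece we form a space that agrees with $N$ on the inside and with $M$ on the outside. It satisfies enough Poincar\'e duality to have a loop theorem, and this lets us replace it by a $3$-manifold (Proposition~\ref{start}).

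Each later step adds to the matched set a bounded spanning surface for every short cycle in it (Proposition~\ref{fill}). These surfaces need not be far apart, because they can be made incompressible at a scale much larger than the error of the current map.

It remains to choose $K_0$ so that finitely many such steps cut $N$ into bounded pieces. In $\R^3$ one can use a chain mail of round circles. In general we pull $K_0$ back from a fixed compact polyhedron, in which it is constructed by repeated Bing doubling. Its linking is recorded by a finite tower of double covers. Each step lifts the unmatched set one level up the tower, and one further step makes its components bounded.

\section{Partial homeomorphisms}\label{partial}

A manifold of bounded geometry is bi-Lipschitz homeomorphic to a simplicial complex of bounded vertex degree whose simplices are regular and of equal edge length \cite{Bo}. We replace $M$ and $N$ by such complexes. Submanifolds are PL and are closed subsets. For $Z\subset N$ we write $Z^t$ for its closed $t$-neighborhood. A family of sets is \emph{bounded} if their diameters have a common bound, and \emph{$r$-separated} if they are at least $r$ apart.

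A subdivision is \emph{uniform} if the subdivided simplices fall into finitely many affine isomorphism classes. A subpolyhedron is uniform if it is a subcomplex of a uniform subdivision. A PL quasi-isometry is uniform if it is affine on the simplices of a uniform subdivision and only finitely many affine maps between simplices occur. A uniform homeomorphism is bi-Lipschitz.

We will often use the following \emph{finiteness principle}. Given finitely many uniform objects, only finitely many configurations occur in balls of a given radius. So if a PL construction is possible within a bounded distance at each of a set of vertices, we can make one choice for each configuration and obtain uniform results. These divide into finitely many classes, each consisting of disjoint objects. General position is arranged one class at a time.

The manifolds $M$ and $N$ are contractible, hence orientable and one-ended. They are irreducible by Perelman's solution of the Poincar\'e conjecture \cite{MT}. We need three more standard facts.

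\begin{enumerate}[(F1)]
\item The union of a compact set and its bounded complementary components has diameter bounded in terms of the diameter of the set. This follows from uniform contractibility.
\item Let $Q\subset N$ be an irreducible $3$-dimensional submanifold and $E\subset Q$ a compact one. Adding to $E$ the bounded components of $N\setminus E$ that lie in $Q$ makes it irreducible. The components of the result are aspherical by the sphere theorem, and so have torsion-free fundamental groups. By (F1), every compact subset of $Q$ thus lies in an aspherical submanifold of $Q$ of controlled diameter.
\item (Waldhausen \cite{Wa}, \cite[Theorem 13.6]{He}.) Suppose that a map between compact connected orientable irreducible $3$-manifolds with nonempty boundary is an isomorphism on $\pi_1$ and a homeomorphism of boundaries. Then the boundary map extends to a homeomorphism.
\end{enumerate}

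A map is a \emph{$\pi_1$-equivalence} if it is bijective on components and an isomorphism on each fundamental group. For the controlled version, let $\varphi\colon P\to Q\subset N$ be a surjective map, and write $Q_Z=Q\cap Z$ and $P_Z=\varphi^{-1}(Z)$. We call $\varphi$ a \emph{$c$-equivalence} if the following hold for every $Z\subset N$.
\begin{enumerate}[(E1)]
\item Every path in $Q_Z$ from $\varphi(x)$ to $\varphi(x')$ is homotopic in $Q_{Z^c}$, rel endpoints, to the image of a path in $P_{Z^c}$ from $x$ to $x'$.
\item Every loop in $P_Z$ whose image is null-homotopic in $Q_Z$ is null-homotopic in $P_{Z^c}$.
\end{enumerate}
Taking $Z=N$ shows that $\varphi$ is then a $\pi_1$-equivalence. A surjective map boundedly homotopic to $\varphi$ has the same properties with a larger $c$.

\begin{lemma}\label{local}
\begin{enumerate}[\rm (i)]
\item If {\rm (E1)} and {\rm (E2)} hold for all $Z$ of diameter at most $3c$, then $\varphi$ is a $2c$-equivalence.
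\item Let $\varphi\colon P\to N$ be a $c$-equivalence and $R\subset N$ a $3$-dimensional submanifold. If $\varphi$ is a homeomorphism over $(\partial R)^{3c}$, then $P_R\to R$ is a $2c$-equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
Triangulate the given path or null-homotopy so that all simplices have images of diameter at most $c$. Keep the given lift on the boundary. Lift the other vertices arbitrarily and the other edges by (E1). If a triangle has image $\tau$, its lifted boundary lies over $\tau^c$ and has null-homotopic image there, so (E2) fills it over $\tau^{2c}$. This proves (i).

For (ii), use $\varphi^{-1}$ on the simplices that map into $(\partial R)^{3c}$. The others are more than $2c$ from $\partial R$, so their lifts stay over $R$.
\end{proof}

By induction over skeleta, the given quasi-isometry lies at bounded distance from a uniform map $f\colon M\to N$, and there are a map $g\colon N\to M$ and bounded homotopies $gf\simeq 1$ and $fg\simeq 1$. Orient $M$ and $N$ so that $f$ has degree one. Using $g$ and uniform contractibility, we see that $f$ is a $c_0$-equivalence for some $c_0$. We take $c_0$ also to bound the diameters of the simplices of $N$ and of the tracks of both homotopies, measured in $N$. Finally we rescale $N$ so that $c_0=1/100$.

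A \emph{partial homeomorphism} $(\varphi,K)$ consists of a nonempty uniform $3$-dimensional submanifold $K\subset N$ and a uniform map $\varphi\colon M\to N$ at bounded distance from $f$, subject to three conditions. Here $Q=N\setminus\Int K$ and $P=\varphi^{-1}(Q)$.
\begin{itemize}
\item $\varphi$ is a homeomorphism over $K$.
\item $P$ and $Q$ are irreducible.
\item $\varphi\colon P\to Q$ is a $c$-equivalence for some $c$.
\end{itemize}
Any map at bounded distance from $f$ has degree one, so surjectivity is automatic.

For subpolyhedra $K\subset K'$ of $N$, we say that $K'$ \emph{fills $K$ at scale $d$} if the mod $2$ one-cycles in $K$ of diameter at most $d$ bound a bounded family of chains in $K'$.

\section{Towers of double covers}\label{towers}

In this section and the next, coefficients are $\Z/2$. For a closed set $C\subset Y$ put $H^p_C(Y)=H^p(Y,Y\setminus C)$. We say that its elements, and their images, are \emph{supported on $C$}. A real function $a$ on $Y$ defines a class $\delta a\in H^1_{\{a=0\}}(Y)$, which counts changes of sign along paths and vanishes in $H^1(Y)$. Functions, subsets and classes keep their names when pulled back.

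Let $V$ be a closed neighborhood of $\{a=b=0\}$. We say that the pair $(a,b)$ \emph{splits in $V$} if $\delta a\cdot\delta b=0$ in $H^2_V(Y)$. This product is the Mayer--Vietoris boundary of $\delta a$ for the two closed sets
\begin{equation}\label{sides}
\{a=0,\ b\geq 0\}\cup V,\qquad \{a=0,\ b\leq 0\}\cup V.
\end{equation}
So if $(a,b)$ splits, then $\delta a=x+x'$ in $H^1_{\{a=0\}\cup V}(Y)$, with $x$ and $x'$ supported on these two sets respectively.

The next lemma is a cohomological form of Bing doubling \cite{Bi}. Its iteration in Lemma~\ref{cantor} is modeled on the approximation of codimension two submanifolds by Cantor sets, due to Daverman and Edwards \cite{DE}.

\begin{lemma}\label{double}
Let $a,b,w$ be PL functions on a compact polyhedron $Y$, let $V$ be a closed neighborhood of $\{a=b=0\}$, and let $\epsilon>0$. There are two pairs of PL functions whose zero sets have disjoint closed neighborhoods
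\[V_1\subset V\cap\{w>-\epsilon\},\qquad V_2\subset V\cap\{w<\epsilon\}\]
with the following property. If the two pairs split in $V_1$ and $V_2$ after pullback to a polyhedron $Y'$, then $(a,b)$ splits in $V$ on a double cover of $Y'$ whose class is supported on $V$.
\end{lemma}

\begin{proof}
Choose $0<\eta<\epsilon$ with $\{|a|,|b|\leq\eta\}\subset\Int V$. The pairs are $(a,b')$ and $(b,a')$, where
\[b'=\min(\eta-|b|,\ \eta+w),\qquad a'=\min(\eta-|a|,\ \eta-w).\]
The sets $S_1=\{a=0,\ b'\leq 0\}$ and $S_2=\{b=0,\ a'\leq 0\}$ are disjoint, since a common point would have $w\leq-\eta$ and $w\geq\eta$. They contain the two zero sets. Take $V_1$ and $V_2$ so thin that the stated inclusions hold and $S_1\cup V_1$ misses $S_2\cup V_2$.

On $Y'$, \eqref{sides} gives $\delta a=x+x'$ and $\delta b=y+y'$. Here $x$ and $y$ are supported on $V$, while $x'$ and $y'$ have disjoint supports. Hence in $H^2_V(Y')$,
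\[0=x'y'=\delta a\cdot\delta b+\delta a\cdot y+x\cdot\delta b+xy.\]
A product vanishes in $H^2_V$ if one factor is supported on $V$ and the other vanishes in absolute cohomology. So $\delta a\cdot\delta b=xy$. For the same reason, $xy$ vanishes on the double cover defined by $x$.
\end{proof}

Fix $n$. Let $\Sigma=\partial[-1,1]^{n+1}$ and $\Delta=\Sigma\cap[0,1]^{n+1}$, with the maximum metric, and let $\pi\colon\Sigma\to\Delta$ take absolute values of coordinates. A subset of $\Delta$ is \emph{small} if its diameter is less than $1/2$. A subset of a space over $\Delta$ is small if its image is. A compact subset of $\Delta$ is \emph{fragmented} if its components are small. It is then a finite disjoint union of small compact sets, so it has fragmented polyhedral neighborhoods.

A \emph{tower} consists of a fragmented subpolyhedron $J\subset\Delta$ and double covers
\[Y_k\to\dots\to Y_1\to Y_0=\pi^{-1}(\Delta\setminus\Int J),\]
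each defined by a class with small support. To \emph{prolong} it is to restrict it by enlarging $J$, and then add further such covers on top.

\begin{lemma}\label{cantor}
Let $a,b$ be PL functions on the top $Y$ of a tower, and let $V$ be a small closed neighborhood of $\{a=b=0\}$. Then $(a,b)$ splits in $V$ on the top of some prolongation.
\end{lemma}

\begin{proof}
Embed $Y$ in a Euclidean space. Let $w_1,w_2,\dots$ list the coordinate functions minus rational constants, each infinitely often. Starting from $(a,b)$ and $V$, apply Lemma~\ref{double} at stage $m$ to every pair from the previous stage, with $w=w_m$ and $\epsilon=1/m$. This gives $2^m$ pairs with disjoint neighborhoods. Call the union of these neighborhoods $V^{(m)}$.

No $w_m$ takes both signs on a component of $C=\bigcap V^{(m)}$, so $C$ is totally disconnected. The projection $Y\to\Delta$ is injective on each simplex of some triangulation. So the image $C'$ of $C$ is a finite union of zero-dimensional compact sets, and is itself zero-dimensional. Every continuum in $J\cup C'$ with more than one point therefore lies in $J$, and $J\cup C'$ is fragmented.

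Replace $J$ by a fragmented polyhedral neighborhood of $J\cup C'$. For large $m$, the top of the restricted tower misses $V^{(m)}$, so all pairs of stage $m$ split. Now go back through the stages, using Lemma~\ref{double} at each pair. This adds $2^m-1$ double covers, all with classes supported on $V$.
\end{proof}

\begin{prop}\label{model}
Let $a\colon\Sigma\to\R$ be the sum of the coordinates. There is a tower such that $\delta a\in H^1_{\{|a|\leq 1/2\}}(Y_k)$ is a finite sum of classes supported on small subsets of $\{|a|\leq 1/2\}$.
\end{prop}

\begin{proof}
Choose PL functions $b_1,\dots,b_q$ on $\Delta$ such that the sets $\{b_j\geq-1\}$ are small and the sets $\{b_j\geq 1\}$ cover $\Delta$. We construct successive prolongations on which
\[\delta a=x_1+\dots+x_{j-1}+\delta a_j,\]
where the $x_i$ are as required and the zero set of the PL function $a_j$ lies in
\[O_j=\{|a|<1/2,\ b_1<1,\ \dots,\ b_{j-1}<1\}.\]
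Begin with $J=\emptyset$ and $a_1=a$. Given $a_j$, choose a polyhedral neighborhood $V$ of $\{a_j=b_j=0\}$ inside $O_j\cap\{|b_j|<1\}$. By Lemma~\ref{cantor} we may assume that $(a_j,b_j)$ splits in $V$. Then $\delta a_j=x_j+x'$, where $x_j$ has small support in $O_j$ and $x'$ is supported on a compact polyhedron $C\subset O_{j+1}$.

Pass to the double cover defined by $x_j$. There $x'$ vanishes in absolute cohomology, so it is the coboundary of a locally constant function on the complement of $C$. Thus $x'=\delta a_{j+1}$ for a PL function $a_{j+1}$ with zero set $C$. Since $O_{q+1}$ is empty, $\delta a_{q+1}=0$.
\end{proof}

\section{Obstacles}\label{obstacles}

A closed set $K\subset N$ is an \emph{obstacle} if there are $d$ and $k$ with the following property. Whenever $K\subset K_0\subset\dots\subset K_{k+1}$, where the $K_i$ are subpolyhedra and each $K_{i+1}$ fills $K_i$ at scale $d$, the components of $N\setminus K_{k+1}$ form a bounded family. An obstacle is nonempty, and any closed set containing one is an obstacle. We call a set \emph{$r$-sparse} if it is the union of a bounded $r$-separated family of compact sets.

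\begin{prop}\label{obstacle}
For every $r>0$ there are an $r$-sparse obstacle $K$ and a number $\rho$ such that no sphere in $N\setminus K$ encloses a metric ball of radius $\rho$.
\end{prop}

\begin{proof}
Let $n$ be as in the definition of finite asymptotic dimension, and take the tower of Proposition~\ref{model}. Write $J$ as a finite union of small compact sets at mutual distance at least $\eta$, where $0<\eta\leq 1$, and put $L=r/\eta$. Cover $N$ by bounded $3L$-separated families $\cU_0,\dots,\cU_n$. Define a $(1/L)$-Lipschitz map
\[\psi=(t_0,\dots,t_n)\colon N\to\Delta,\qquad t_i(x)=\max\Bigl(0,\ 1-\frac1L\dist\bigl(x,\textstyle\bigcup\cU_i\bigr)\Bigr).\]
Choose $d$ so that every $U^L$ with $U\in\bigcup_i\cU_i$ has diameter at most $d-1$. On a small subset of $\Delta$ some coordinate is everywhere positive. So its preimage is a union of $L$-separated sets of diameter at most $d-1$. It follows that $K=\psi^{-1}(J)$ is $r$-sparse.

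Each subset $\Omega\subset N$ determines a lift $\psi_\Omega\colon N\to\Sigma$ of $\psi$. If $t_i(x)>0$, then $x$ is within $L$ of a unique $U\in\cU_i$. We give the $i$th coordinate the sign $+$ if $U$ meets $\Omega$, and $-$ otherwise. Put $a_\Omega=a\circ\psi_\Omega$ and $G=\{|a_\Omega|\leq 1/2\}$. Then $a_\Omega(x)\geq 1$ if the $d$-ball about $x$ lies in $\Omega$, and $a_\Omega(x)\leq-1$ if it misses $\Omega$. Also $\psi_\Omega(N\setminus K)\subset Y_0$. On any subset of $N\setminus K$ where $\psi_\Omega$ lifts to $Y_k$, Proposition~\ref{model} gives
\begin{equation}\label{sum}
\delta a_\Omega=\sum_j x_j\quad\text{in } H^1_G,
\end{equation}
a locally finite sum of classes supported on subsets of $G$ of diameter at most $d-1$.

We first show that $K$ is an obstacle. Let $K_0,\dots,K_{k+1}$ be given, and let $x$ be a class of degree one on $N\setminus K_i$ whose support has diameter at most $d-1$. By duality, $x$ is given by intersection with a $2$-chain of diameter at most $d$ whose boundary lies in $K_i$. A chain in $K_{i+1}$ closes this up to a cycle of bounded diameter, and that cycle bounds a $3$-chain of bounded diameter. Hence $x$ vanishes on every loop in $N\setminus K_{i+1}$. There is also a constant $T$, independent of $x$, such that $x$ vanishes on every path in $N\setminus K_{i+1}$ whose ends are more than $T$ from its support.

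By the statement about loops and induction on $i$, the map $\psi_\Omega$ lifts to $Y_i$ on $N\setminus K_i$. So \eqref{sum} holds on $N\setminus K_k$. Let $\Omega$ be a ball of radius $R>T+d$, and consider a path in $N\setminus K_{k+1}$ from its center to a point at distance $2R$. The left side of \eqref{sum} has value $1$ on this path, and every term on the right has value $0$. So there is no such path, and all components of $N\setminus K_{k+1}$ have diameter at most $2R$.

We turn to spheres. Fix $R$ so large that every cycle of diameter at most $d$ bounds within distance $R/2-2d$ of itself. Given a vertex $o$, let $\ell_+$ be a geodesic ray from $o$ in the $1$-skeleton. Edge distance from $o$ defines a map $\ell_+^R\to\ell_+$ of bounded displacement. Extend it to a PL map $\kappa\colon N\to N$ whose displacement is bounded independently of $o$. Then $\kappa$ has degree one. Take a generic ray that starts near $o$ and misses $\ell_+$. Its preimage under $\kappa$ is a proper $1$-manifold with an odd number of endpoints, so it contains a ray $\ell_-$. This ray misses $\ell_+^R$ and starts within a fixed distance $\rho_0$ of $o$. Join the two rays inside the $\rho_0$-ball about $o$ to obtain a locally finite $1$-cycle $\ell$.

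Suppose that a sphere $\sigma\subset N\setminus K$, transverse to $\ell$, encloses the ball of radius $\rho_0+R$ about $o$. Take $\Omega=\ell_+^{R/2}$. Since $\sigma$ is simply connected, \eqref{sum} holds on $\sigma$, and each $x_j$ is the coboundary of a function $n_j$ that is locally constant off its support. Thus on $\sigma\setminus G$ the indicator function of $\{a_\Omega>0\}$ equals $\sum n_j$ plus a constant. Sum this identity over the points of $\sigma\cap\ell$. The left side gives $|\sigma\cap\ell_+|$, which is odd. The constant contributes an even number. The contribution of $n_j$ is the linking number of $\ell$ with a cycle of diameter at most $d$ near $G\cap\sigma$. That cycle bounds in the complement of $\ell$ by the choice of $R$, so this contribution is zero. The contradiction shows that $\rho=\rho_0+R+1$ will do.
\end{proof}

\begin{prop}\label{irred}
For every $r>0$ there is an $r$-sparse obstacle $K_0$ which is a uniform $3$-dimensional submanifold, and for which $N\setminus\Int K_0$ is connected, noncompact and irreducible.
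\end{prop}

\begin{proof}
Take $K'$ and $\rho$ from Proposition~\ref{obstacle} for $r+2$, and let $d'$ bound the diameters of the pieces of $K'$. Take a second obstacle $K''$ that is $2(\rho+d'+r+2)$-sparse. Then $K'\cup(K'')^\rho$ is $(r+2)$-sparse, as one sees by grouping each piece of $(K'')^\rho$ with the pieces of $K'$ within $r+2$ of it. Thicken this set by at most $1$ to a uniform submanifold, and add to each component its bounded complementary components. By (F1) the result $\widehat K$ is $r$-sparse, and each of its components has connected boundary.

Let $K_0$ consist of the components of $\widehat K$ that are not enclosed by any sphere in $N\setminus\widehat K$. A component that meets $K''$ contains a $\rho$-ball, so it is retained. Hence $K_0$ is an obstacle. Its components are compact with connected boundary, so $N\setminus\Int K_0$ is connected and noncompact.

Suppose that a sphere $\sigma\subset N\setminus K_0$ encloses part of $K_0$, and choose it to meet as few components of $\widehat K$ as possible. It meets at least one, by the definition of $K_0$. That component lies in a ball $B$ with $\partial B\subset N\setminus\widehat K$, and $B$ misses $K_0$. Pushing $\sigma$ radially out of $B$, into a thin collar of $\partial B$, lowers the number of components that it meets. This contradiction proves irreducibility.
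\end{proof}

\section{Formal $3$-manifolds}\label{formal}

For a CW complex $Y$, let $Y^\natural$ be the aspherical complex obtained by attaching cells of dimension at least three. A \emph{formal $3$-manifold} is a CW complex $Y$ with finitely many components and finitely generated fundamental groups, containing a closed oriented surface $\partial Y$, such that:
\begin{enumerate}
\item[(A)] The class $[\partial Y]$ vanishes in $H_2(Y^\natural;\Q)$.
\item[(D)] Let $\cL$ be a local system of rational vector spaces on $Y$. If a class $z\in H_1(\partial Y;\cL)$ vanishes in $H_1(Y;\cL)$, then its Poincar\'e dual in $H^1(\partial Y;\cL)$ extends over $Y$.
\end{enumerate}
Two complexes with the same boundary are \emph{equivalent} if their aspherical complexes are homotopy equivalent rel boundary. Conditions (A) and (D) depend only on the equivalence class, and they hold for compact oriented $3$-manifolds. A complex equivalent to a compact $3$-manifold is \emph{realizable}.

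\begin{lemma}\label{moves}
A formal $3$-manifold remains one when we attach a $2$-cell along a loop of finite order, attach a $2$-handle to the boundary, or remove a $1$-handle.
\end{lemma}

\begin{proof}
Condition (A) is clear in each case. The first operation changes neither $H_1$ nor $H^1$ with rational local coefficients, so it preserves (D).

The second glues to $Y$ an oriented manifold $C$, the union of a collar and a handle. A $2$-chain bounding $z$ is the sum of a chain in $Y$ and a chain in $C$, whose boundaries on $\partial Y$ cancel. Apply (D) to the boundary of the first, and take the Poincar\'e dual of the second. The two classes agree on $\partial Y$, so they glue by Mayer--Vietoris.

For the third, let $Y=Y'\cup(\text{$1$-handle})$. A local system on $Y'$ extends over $Y$ after adding a constant summand of large infinite rank. Represent $z\in H_1(\partial Y';\cL)$ away from the feet of the handle, apply (D) in $Y$, and restrict to $Y'$. The resulting class is dual to $z$ on $\partial Y'$ minus two disks, and hence on $\partial Y'$.
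\end{proof}

The next lemma is a version of the algebraic loop theorem. For Poincar\'e duality pairs, see Crisp \cite{Cr}, and see Hillman \cite{Hi} for the splitting of handles in the aspherical case. We give a proof under our weaker hypotheses.

\begin{lemma}\label{loop}
Let $Y$ be a formal $3$-manifold.
\begin{enumerate}[\rm (i)]
\item A component of $\partial Y$ that is not $\pi_1$-injective contains an essential simple loop of finite order in $Y$.
\item If a simple loop $\gamma\subset\partial Y$ is null-homotopic in $Y$, then $Y$ is equivalent to a complex $Y'\cup(\text{$1$-handle})$ in which $\gamma$ is the belt circle of the handle.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $Y$ is connected. Let $G=\pi_1(Y)$, let $\widetilde Y$ be the universal cover, and take $\cL=\Q G$. Then (D) applies to every $1$-cycle on $\partial\widetilde Y$, and shows that its intersection cocycle extends over $\widetilde Y$, where it is exact. So all intersection numbers on $\partial\widetilde Y$ vanish, and its components are planar. By Maskit's theorem \cite{Ma}, the subgroup defining a planar regular cover of a closed orientable surface is normally generated by powers of finitely many disjoint simple loops. This gives (i).

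For (ii), triangulate $\partial Y$ so that $\gamma$ is the core of an annular subcomplex with no interior vertices, all of whose interior edges cross $\gamma$. Its lifts are disjoint annuli $A_g$, $g\in G$. Choose a connected $G$-invariant graph $\Lambda\subset\widetilde Y$ with finite quotient that contains the $1$-skeleton of $\partial\widetilde Y$. For a set $X$ of vertices, let $\delta X$ be the set of edges of $\Lambda$ with exactly one end in $X$. Call $X$ a \emph{$g$-cut} if $\delta X$ is finite and its edges in $\partial\widetilde Y$ are exactly the interior edges of $A_g$.

Such cuts exist. Indeed, by (D) there is a rational function on the vertices whose coboundary has finite support in $\Lambda$ and restricts to the intersection cocycle of the core of $A_1$. It is constant on each boundary circle of $A_1$. The set where it exceeds the mean of these two values is a $1$-cut.

We now use the counting argument of Dunwoody and Kr\"on, as presented in \cite{Kr}. Let $\mathcal X$ be the set of $g$-cuts, for all $g$, with $|\delta X|$ least. Both sides of such a cut are connected, since a component missing $A_g$ could be moved to the other side. An edge lies in only finitely many cuts of a given size with connected sides \cite[Lemma 2.1]{Kr}. Say that two cuts \emph{cross} if all four intersections of their sides are nonempty. A cut in $\mathcal X$ that crosses $X$ has an edge in any connected subgraph containing $\delta X$. So $X$ crosses only a finite number $\mu(X)$ of members of $\mathcal X$. Choose a $1$-cut $X\in\mathcal X$ with $\mu(X)$ least.

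Suppose that $X$ crosses $gX$. Let $X_1$ be the side of $X$ that misses $A_g$, and $X_2$ the side of $gX$ that misses $A_1$. Then $X_1\setminus X_2$ is a $1$-cut and $X_2\setminus X_1$ is a $g$-cut. Both belong to $\mathcal X$, because
\[|\delta(X_1\setminus X_2)|+|\delta(X_2\setminus X_1)|\leq|\delta X_1|+|\delta X_2|.\]
A cut that crosses one of them crosses $X$ or $gX$, and a cut that crosses both crosses $X$ and $gX$ \cite[Lemma 3.1]{Kr}. The cuts $X$ and $gX$ cross neither. Hence $\mu(X_1\setminus X_2)+\mu(X_2\setminus X_1)<2\mu(X)$, a contradiction.

The translates of $X$ are therefore nested, and they are the edges of a tree $\mathcal T$ \cite{Du}. The group $G$ permutes these edges freely. There is an equivariant map $\partial\widetilde Y\to\mathcal T$ that projects $A_g$ onto the edge $gX$ and is locally constant elsewhere. Its graph embeds $\partial Y$ in $(\widetilde Y\times\mathcal T)/G$, which is homotopy equivalent to $Y$ rel $\partial Y$. The part of this space over the open edge is simply connected, so up to equivalence it is a $1$-handle with belt circle $\gamma$. The vertex groups are free factors of $G$, so they are finitely generated.
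\end{proof}

For a collection $\cC$ of loops in a space $Y$, write $Y/\cC$ for the result of attaching $2$-cells along them.

\begin{prop}\label{realize}
Let $Y_1$ and $Y_2$ be formal $3$-manifolds glued along a union $F$ of boundary components, with opposite orientations. Suppose that $Y_1\cup Y_2$ is equivalent to a compact orientable irreducible $3$-manifold $E$ with no closed components. Let $W$ be a compact $3$-manifold with $F\subset\partial W$, such that
\begin{enumerate}
\item[$(*)$] for every collection $\cC$ of loops in $F$, a loop in $F$ that is null-homotopic in $Y_2/\cC$ is null-homotopic in $W/\cC$.
\end{enumerate}
Then $Y_1\cup_F W$ becomes realizable after successively attaching finitely many $2$-cells along loops of finite order.
\end{prop}

\begin{proof}
We induct on the sum of $2\operatorname{genus}-1$ over the nonspherical components of $F$. Suppose first that $F$ is not $\pi_1$-injective in $Y_i$. By Lemma~\ref{loop}(i), some essential simple loop $\gamma\subset F$ has finite order in $Y_i$. Attach a $2$-cell to $Y_i$ along $\gamma$. The union is still equivalent to $E$, whose fundamental groups are torsion-free. If $i=2$, then $\gamma$ has finite order in $W$ by $(*)$. So it bounds a disk $D\subset W$ by the loop theorem, and $(*)$ persists. In either case, use Lemma~\ref{loop}(ii) to write $Y_i=Y_i'\cup h$ with $h$ a $1$-handle. Seen from the other side of $F$, $h$ is a $2$-handle attached along $\gamma$.

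If $i=1$, replace $(Y_1,Y_2,W)$ by $(Y_1',\,Y_2\cup h,\,W\cup h)$. The new condition $(*)$ is the old one with $\gamma$ added to $\cC$. If $i=2$, identify $h$ with a neighborhood of $D$, and replace the triple by $(Y_1\cup h,\,Y_2',\,W')$, where $W'$ is $W$ cut along $D$. Here $(*)$ persists because $Y_2'/\cC$ maps to $Y_2/\cC$ and $W'/\cC$ is $\pi_1$-injective in $W/\cC$. Neither replacement changes $Y_1\cup Y_2$ or $Y_1\cup W$, and both compress $F$. By Lemma~\ref{moves} the induction hypothesis applies.

Now suppose that $F$ is $\pi_1$-injective on both sides. We show that $Y_1$ itself is realizable. Form a graph of spaces $X$ whose vertex spaces are the components of $Y_1^\natural$ and $Y_2^\natural$. Its edge spaces are the nonspherical components of $F$, and a point for each spherical one. Then $X$ is aspherical, so there is a homotopy equivalence $\theta\colon E\to X$ rel $\partial E$. By \cite[Lemma 6.5]{He} we can arrange that the preimage $S$ of the edge spaces is a closed incompressible surface with no spheres. Take $S$ with as few components as possible. Each component is $\pi_1$-injective in its edge space, with image of finite index.

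We claim that the equivariant map from the tree dual to $S$ to the Bass--Serre tree of $X$ is injective, for each component of $E$. Otherwise two adjacent edges have the same image $e$. They correspond to boundary planes of the universal cover $\widetilde R$ of a piece $R$ of $E$ cut along $S$. The intersection $H$ of their stabilizers has finite index in both. The two planes give homologous closed boundary components of $\widetilde R/H$, so this manifold is compact and has no other boundary. Hence $R$ misses $\partial E$, and $\pi_1(R)$ preserves the pair of planes and fixes $e$. So $\theta|_R$ is homotopic rel $\partial R$ into the edge space. Pushing it across removes $\partial R$ from $S$, a contradiction.

It follows that the components of $S$ and the pieces of $E$ map by homotopy equivalences to distinct edge and vertex spaces. An edge space $F_e$ that is missed cuts off a part $X_e$ of $X$ that is disjoint from $\partial E$ and homotopy equivalent to $F_e$. Summing (A) over the vertex spaces of $X_e$ gives $[F_e]=0$ in $H_2(X_e;\Q)$, which is impossible if $F_e$ is a surface of positive genus. So only spherical components of $F$ are missed, and the missed vertex spaces are contractible. Homotope $\theta|_S$ to a homeomorphism onto the nonspherical part of $F$. Each component of $Y_1$ is now realized by removing balls from a piece of $E$ or from $S^3$.
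\end{proof}

\section{The first partial homeomorphism}\label{first}

Let $C\subset N$ be a $3$-dimensional submanifold. We construct a space that agrees with $N$ well inside $C$ and with $M$ well outside it. First identify two points $x,x'\in M$ whenever they have the same image $y\in C$. For each such pair, (E1) gives a path $\omega$ from $x$ to $x'$ whose image is null-homotopic in the $c_0$-ball about $y$. It becomes a loop in the quotient. If that ball lies in $C$, the loop is already null-homotopic. Otherwise attach a $2$-cell along it, and map the cell to $N$ by the null-homotopy. We call the resulting complex $Z$ the \emph{hybrid over $C$}. It comes with a factorization of $f$,
\[M\xrightarrow{\ q\ }Z\xrightarrow{\ p\ }N,\]
in which $p$ is a homeomorphism over $C\setminus(\partial C)^{2c_0}$ and $q$ is a homeomorphism over $N\setminus C^{2c_0}$. Write $Z_R=p^{-1}(R)$ and $M_R=f^{-1}(R)$. Whenever we choose a submanifold $R$, we take $\partial R$ transverse to $f$.

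\begin{lemma}\label{hybrid}
Let $R\subset N$ be a compact $3$-dimensional submanifold.
\begin{enumerate}[\rm (i)]
\item The map $p$ is a $5c_0$-equivalence.
\item If $\partial R$ misses $C^2$, then $q\colon M_R\to Z_R$ is a $\pi_1$-equivalence.
\item If $\dist(\partial R,\partial C)\geq 10$, then $Z_R$ is a formal $3$-manifold with boundary $Z_{\partial R}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a path in $Z$ with ends in $q(M)$. Push it off the new $2$-cells and into the $1$-skeleton of a fine subdivision. Its edges lift to $M$, and the paths $\omega$ join consecutive lifts. So it is homotopic to the image of a path in $M$ with prescribed ends, by a homotopy that stays over the $4c_0$-neighborhood of its projection. Since $f$ is a $c_0$-equivalence, (i) follows. So does surjectivity in (ii).

For injectivity, define $s\colon Z\to M$ to be $gp$ over $C^{1/2}$ and $q^{-1}$ outside $C^1$, using the homotopy $gf\simeq 1$ in between. Then $s(Z_R)\subset M_R$, and the same homotopy shows that $sq$ is homotopic to the identity of $M_R$.

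For (iii), the chain $q_*[M_R]$ has boundary $[Z_{\partial R}]$ because $f$ has degree one. This gives (A). To prove (D), let $u\geq0$ be a close generic PL approximation to $\dist(\cdot,C)$ on $R$. For an interval $I$, write $R_I=u^{-1}(I)$, and write $M_I$ and $Z_I$ for its preimages. Let $\cL$ be a local system on $Z_R$, and let $w$ be a $2$-chain bounding a cycle $z$ on $Z_{\partial R}$.

Over $R_{[0,8]}$, the system $\cL$ is pulled back by $p$. Indeed, (E1) identifies its stalks over any one point, (E2) makes these identifications consistent, and $p$ is a homeomorphism near $\partial R\cap C$. So $p_*w$ defines a class in $H_2(R_{[0,8]},\partial R_{[0,8]};\cL)$. Let $\xi_1$ be its Poincar\'e dual. Over $[1,\infty)$ we have $Z=M$, and there $w$ has a Poincar\'e dual $\xi_2$.

Since $f$ has degree one, the classes $w$ and $f^*\xi_1\cap[M]$ in $H_2(M_{[2,8]},\partial M_{[2,8]};\cL)$ have the same image under $f_*$. Applying $g$ shows that their restrictions to $M_{[4,6]}$ are equal. That is, $f^*\xi_1=\xi_2$ on $M_{[4,6]}$. So $p^*\xi_1$ on $Z_{[0,6]}$ and $\xi_2$ on $Z_{[4,\infty)}$ glue to a class on $Z_R$. Its restriction to the boundary is dual to $z$.
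\end{proof}

\begin{prop}\label{start}
Let $K_0$ be given by Proposition~\ref{irred} for $r=140$. Then there is a partial homeomorphism $(\varphi,K_0)$.
\end{prop}

\begin{proof}
Put $Q=N\setminus\Int K_0$, and let $A$ be one of the $140$-separated pieces of $K_0$. By the finiteness principle, all the choices below can be made uniformly in $A$.

Choose compact submanifolds $A=B_0\subset B_1\subset\dots\subset B_6$ with $B_i^{10}\subset B_{i+1}\subset B_i^{11}$, with one modification. Before choosing $B_5$, add to $B_4$ those of its bounded complementary components that miss $K_0$. Then $E=B_4\setminus\Int A$ is irreducible by (F2). The sets $B_6$ for different pieces are disjoint. For $B_6$ lies in the union of $A^{66}$ and the added components, and an added component has frontier in $A^{44}$ and misses $K_0$. It therefore misses the $66$-neighborhoods of the other pieces, and the components added to them.

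Let $Z$ be the hybrid over $B_1\cup(B_5\setminus\Int B_3)$, and put
\[Y_1=Z_{B_2\setminus\Int A},\qquad Y_2=Z_{B_4\setminus\Int B_2},\qquad W=M_{B_6\setminus\Int B_2},\qquad F=M_{\partial B_2}.\]
By Lemma~\ref{hybrid}(iii), $Y_1$ and $Y_2$ are formal $3$-manifolds. By Lemmas~\ref{hybrid}(i) and~\ref{local}(ii), their union is equivalent to $E$. By Lemma~\ref{hybrid}(ii), $q$ is a $\pi_1$-equivalence from $W$ to a space containing $Y_2$, and this gives $(*)$. So Proposition~\ref{realize} provides a compact $3$-manifold $X_A$, with boundary $\partial A\sqcup M_{\partial B_6}$, which is equivalent to $Y_1\cup W$ with finitely many loops of finite order successively killed. Let $M'$ be obtained from $M$ by replacing each $M_{B_6}$ by $A\cup X_A$.

We first identify $M'$ with $M$. Add to each component of each $M_{B_6}$ its bounded complementary components. The resulting manifolds are nested or disjoint, and they form a bounded family by (F1). Let $H$ be a maximal one, and let $H'$ be the corresponding part of $M'$. The manifold $H$ is irreducible and has connected boundary. By Lemma~\ref{hybrid}(ii), applied to the hybrid over $B_1$, the space $A\cup Y_1\cup W$ is equivalent to $M_{B_6}$. So $\pi_1(H')$ is obtained from the torsion-free group $\pi_1(H)$ by killing elements of finite order. Hence there is a map $H'\to H$ that is the identity on the boundary and an isomorphism on $\pi_1$.

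Since $H_1(M)=0$, the map $H_1(\partial H)\to H_1(H)$ is onto. The same holds for $H'$, which is therefore orientable. Write $H'=H''\,\#\,H'''$ with $H''$ irreducible and $H'''$ closed. As $\pi_2(H)=0$, we obtain a map $H''\to H$ of degree one, which must be onto on $\pi_1$. So $H'''$ is simply connected and is $S^3$. Now (F3) gives a homeomorphism $H\to H'$ rel boundary. These homeomorphisms identify $M$ with $M'$.

Next we define $\varphi\colon M'\to N$. It is the identity on each $A$, and it equals $f$ outside the sets $A\cup X_A$. By (F2), $B_6\setminus\Int A$ lies in an aspherical submanifold of $Q$ of bounded diameter with torsion-free fundamental groups. So $p\colon Y_1\cup W\to Q$ induces a map of $X_A$ into that submanifold, equal to $p$ on $\partial X_A$. We use this map on $X_A$, pushing its interior off $\partial Q$. Viewed on $M$, the map $\varphi$ lies at bounded distance from $f$ and is a homeomorphism over $K_0$.

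Let $Z'$ be the hybrid over the union of all the sets $B_1$. Then $Z'_Q\to Q$ is a $10c_0$-equivalence, by Lemmas~\ref{hybrid}(i) and~\ref{local}(ii). The manifold $P=\varphi^{-1}(Q)$ is obtained from $Z'_Q$ by replacing each $Y_1\cup W$ by $X_A$. So there is a map $\alpha$ from the $2$-skeleton of $Z'_Q$ to $P$, with $\varphi\alpha$ boundedly homotopic to $p$. Every path in $X_A$ with ends on $\partial X_A$ is homotopic to the image of a path in $Y_1\cup W$, and every component of $X_A$ has boundary. Applying $\alpha$ to lifts of paths and null-homotopies therefore proves (E1) and (E2) for $\varphi\colon P\to Q$, with a larger constant.

Finally, suppose that a sphere in $P$ encloses part of $\varphi^{-1}(K_0)$. It is homologous in $P$ to the boundary of that part, and its image is null-homotopic in $Q$. So a nonempty compact union of components of $\partial Q$ is null-homologous in $Q$. This is impossible because $Q$ is connected and noncompact. Hence $P$ is irreducible.
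\end{proof}

\section{Cutting along surfaces}\label{cutting}

Let $(\varphi,K)$ be a partial homeomorphism. A \emph{system} in $Q$ or $P$ is a uniform, properly embedded, oriented surface whose components are compact and form a bounded family. The \emph{complexity} of a component is its first Betti number, plus $1/2$ if it has boundary. The complexities in a system are bounded. Surgery along a nonempty family of disjoint essential circles replaces a component by components of smaller complexity. Here a circle is essential if it bounds no disk in the surface.

\begin{lemma}\label{compress}
Let $S$ be a system. Suppose that some of its components are given compressing disks, which form a bounded family but may meet each other and the other components. Then surgery along a bounded family of disks turns $S$ into a system in which each old component is either unchanged or replaced by components of smaller complexity. None of the given components is unchanged.
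\end{lemma}

\begin{proof}
By the finiteness principle we may take the disks to be uniform, and divide them into finitely many classes of disjoint disks. We treat the classes in turn.

Discard the disks whose components have already been changed, and make the others transverse to the current surface. Remove the intersection circles that are inessential in the surface by exchanging subdisks, innermost on the surface first. This changes the disks and not the surface. The disks stay disjoint. They also stay bounded, since each acquires only pieces parallel to components that it already met. Now surger the surface along all remaining circles, including the boundaries of the disks, innermost on the disks first. Every component that changes is surgered along disjoint essential circles.
\end{proof}

A component $S_j$ of a system in $Q$ is \emph{$T$-incompressible} if it is $\pi_1$-injective in $Q\cap S_j^T$.

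\begin{lemma}\label{absorb}
Let $S$ be a system in $Q$ with no closed components. There is a $T$ with the following property. If $S'$ is a union of $T$-incompressible components of $S$, and $S'\times[-1,1]$ is a thin uniform collar, then there is a partial homeomorphism $(\varphi',\,K\cup(S'\times[-1,1]))$.
\end{lemma}

\begin{proof}
Let $Q'=Q\setminus(S'\times(-1,1))$. It is irreducible, because every component of $S'$ meets $\partial Q$. Make $\varphi$ transverse to $S$, so that $F=\varphi^{-1}(S')$ is a system in $P$. We first make $F\to S'$ a homeomorphism. Only finitely many local configurations occur as $S'$ varies, so the bounds in this part of the proof are independent of $S'$ and $T$. We take $T$ larger than all of them.

Suppose that a component of $F$ is not $\pi_1$-injective in $S'$. By (E2) it contains an essential loop that is null-homotopic within a bounded distance. By the loop theorem it has a compressing disk of bounded diameter. Apply Lemma~\ref{compress} to all such components. The image of each surgery circle is null-homotopic in $Q$ within a bounded distance, hence in $S'$ by $T$-incompressibility. So the surgeries are realized by a homotopy of $\varphi$, as in \cite[Lemma 6.5]{He}. This homotopy is bounded, by (F2) applied to $Q'$ and $Q$. Now repeat. The number of repetitions is bounded in terms of the complexities in $\varphi^{-1}(S)$, and at the end every component of $F$ is $\pi_1$-injective in $S'$.

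The fundamental groups of $S'$ are free, so the closed components of $F$ are spheres. They bound a bounded family of balls in $P$. Remove them by redefining $\varphi$ near the maximal balls, again using (F2). Each remaining component maps $\pi_1$-injectively, and injectively on its boundary. By \cite[Theorem 13.1]{He}, or directly if it is a disk, it is homotopic rel boundary to a homeomorphism onto a component of $S'$. Since $\partial F\to\partial S'$ is bijective, a further bounded homotopy gives a uniform map $\varphi'$ that is a homeomorphism over $K\cup(S'\times[-1,1])$. The map $\varphi'\colon P\to Q$ is a $c$-equivalence, with $c$ independent of $S'$ and $T$. The manifold $P'=\varphi'^{-1}(Q')$ is irreducible for the same reason as $Q'$.

It remains to check (E1) and (E2) for $P'\to Q'$. Let $s$ exceed the diameters of the components of the collar, put $c'=c+2s$, and require $T\geq 5c'$. Suppose that a loop in $Q'$ is null-homotopic in $Q$ over a set $Z$ of diameter at most $T$. The null-homotopy meets $S'$ in loops that are null-homotopic in $S'$. Cutting it off along them gives a null-homotopy in $Q'$ over $Z^s$. The same holds for $P'\subset P$, since $F\to S'$ is a homeomorphism. This proves (E2), with constant $c'$, for sets $Z$ of diameter at most $3c'$.

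For such a set $Z$, let $\omega$ be a path in $Q'_Z$ from $\varphi'(x)$ to $\varphi'(x')$. Let $Z_1$ be the union of $Z^c$ and the collar components that meet it. By (E1) there is a path $\beta$ in $P_{Z_1}$ from $x$ to $x'$ with $\varphi'\beta\simeq\omega$ in $Q_{Z_1}$. Choose one that crosses $F$ as few times as possible. If it crosses $F$, the preimage of $S'$ under the homotopy contains an arc joining two crossings of opposite sign. Replace the part of $\beta$ between them by the path in $F$ that corresponds to the image of this arc, and push it off $F$. This lowers the number of crossings. So we may take $\beta$ in $P'$, and then $\varphi'\beta\simeq\omega$ in $Q'$ over $Z^{c'}$ by the previous paragraph. Lemma~\ref{local}(i) now shows that $P'\to Q'$ is a $2c'$-equivalence.
\end{proof}

\begin{prop}\label{fill}
For every partial homeomorphism $(\varphi,K)$ and every $d$, there is a partial homeomorphism $(\varphi',K')$ such that $K'$ fills $K$ at scale $d$.
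\end{prop}

\begin{proof}
First let $S$ be a system in $Q$ with no closed components, and take $T$ from Lemma~\ref{absorb}. By the loop theorem, the components that are not $T$-incompressible have a bounded family of compressing disks. Apply Lemma~\ref{compress} to them. The unchanged components are $T$-incompressible, so we can add their collars to $K$ by Lemma~\ref{absorb}. The new components that have boundary form a system in the new $Q$, with smaller maximal complexity. Repeat with this system and a new $T$. After finitely many rounds nothing is left. Surgery does not change boundaries. So we obtain a partial homeomorphism whose set $K$ contains, for each component $S_j$ of $S$, a chain of bounded diameter with boundary $\partial S_j$.

Now consider the simple edge loops of diameter at most $d+1$ in a uniform triangulation of the original $K$, pushed slightly into its interior. It suffices to fill these. By uniform contractibility they bound a bounded family of embedded oriented surfaces in $N$. We take these surfaces to be uniform, and divide them into finitely many classes of disjoint surfaces.

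For each class in turn, make its surfaces transverse to the current $\partial Q$, intersect them with the current $Q$, and discard closed components. Apply the first paragraph to the resulting system. For each surface of the class, its part in the previous $K$ and the new chains together form a chain of bounded diameter in the enlarged $K$. The boundary of this chain is the given loop.
\end{proof}

\section{Proof of the Main Theorem}\label{mainproof}

Propositions~\ref{irred} and~\ref{start} give a partial homeomorphism $(\varphi_0,K_0)$ in which $K_0$ is an obstacle. Let $d$ and $k$ be its constants. Applying Proposition~\ref{fill} a total of $k+1$ times, we obtain partial homeomorphisms $(\varphi_i,K_i)$ such that each $K_{i+1}$ fills $K_i$ at scale $d$. Put $\varphi=\varphi_{k+1}$, $Q=N\setminus\Int K_{k+1}$ and $P=\varphi^{-1}(Q)$. By the definition of an obstacle, the components of $Q$ are compact and form a bounded family.

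The map $\varphi\colon P\to Q$ is proper and is a $\pi_1$-equivalence. So it pairs the components of $P$ with those of $Q$, inducing isomorphisms of fundamental groups and homeomorphisms of boundaries. All these components are compact, orientable and irreducible, with nonempty boundary. By (F3), each boundary map extends to a homeomorphism. Only finitely many configurations occur, so we can choose the extensions uniformly.

Together with $\varphi$ over $K_{k+1}$, they form a uniform homeomorphism $h\colon M\to N$, which is therefore bi-Lipschitz. For every $x$, the points $h(x)$ and $\varphi(x)$ are equal or lie in the same component of $Q$. Hence $h$ lies at bounded distance from $\varphi$, and so from the given quasi-isometry.\qed

\end{document}
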